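# Polynomial integrals of geodesic and magnetic flows on the two-torus: the degrees are 1, 2, 3, 4 and 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** A long-standing conjecture states that a geodesic flow on the two-torus has no irreducible polynomial first integral of degree greater than two. We disprove it and determine all possible degrees. There are real-analytic metrics, arbitrarily close to flat ones, with irreducible integrals of degree 3, 4 and 6. Conversely, for every smooth metric and every smooth magnetic field, the only possible degrees are 1, 2, 3, 4 and 6. The bound comes from a crystallographic reflection group acting on the space of compact curves in the transport twistor space of Bohr and Paternain.

## 1. Introduction

Every Riemannian two-torus has the form $\mathbb T=\mathbb C/L$ with $g=\rho^2|dw|^2$. Let $\theta$ be the angle coordinate on the unit tangent bundle $S\mathbb T$, let $X$ be the geodesic vector field, and put $V=\partial_\theta$. A smooth function $\lambda:\mathbb T\to\mathbb R$ defines the magnetic flow, generated by
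$$Y=X+\lambda V.$$

A *polynomial integral* is a smooth real function $F$ on $S\mathbb T$ that is a trigonometric polynomial in $\theta$ and satisfies $YF=0$. Its degree is its degree in $\theta$. These functions form an algebra $\mathcal A(g,\lambda)$.

For $\lambda=0$, the even and odd parts of $F$ are the restrictions of integrals that are homogeneous polynomials in the momenta, that is, Killing tensors. Such an integral is *irreducible* if it is not a polynomial in the energy and integrals of lower degree. If $\mathcal A(g,0)=\mathbb R[G]$ with $G$ nonconstant, then irreducible integrals exist in degree $\deg G$ and in no other degree.

### Previous results

Surfaces of genus at least two have no nontrivial polynomial integrals [Ko], while on the sphere every degree occurs [Ki]. On the torus, integrals of degree at most two correspond to the Liouville metrics $(f_1(x_1)+f_2(x_2))(dx_1^2+dx_2^2)$; see [Ko, BN].

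**Conjecture** (Kozlov–Denisova [KD]; see also Bolsinov–Kozlov–Fomenko [BKF]). *A geodesic flow on the two-torus has no irreducible polynomial integral of degree greater than two.*

The best known results were the following.

- Kozlov and Denisova [KD] proved the conjecture when $\rho^2$ is a trigonometric polynomial.
- Bialy and Mironov [BM1, BM2] wrote the problem as a semi-Hamiltonian system. In degrees 3 and 4 they excluded new examples in its elliptic region.
- Sharafutdinov [Sh] found necessary conditions on the metric.
- Henheik [He] proved rigidity of Liouville metrics under certain deformations that are linear in a parameter.
- Corsi and Kaloshin [CK] found a non-Liouville metric that is integrable in a cone of phase space.
- Agapov, Bialy and Mironov [ABM] constructed magnetic flows with a quadratic integral on one energy level.

To our knowledge, neither a geodesic example of degree greater than two nor any bound on the degree was known.

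### New results

Call $L$ *$m$-admissible* if there are $m$ lines through $0$, equally spaced at angles $\pi/m$, each containing a nonzero vector of $L$.

**Theorem A.** *Let $g$ and $\lambda$ be smooth, and exclude the case where $g$ is flat and $\lambda=0$. If $\mathcal A(g,\lambda)\ne\mathbb R$, then $\mathcal A(g,\lambda)=\mathbb R[G]$ for a single integral $G$. Its degree $m$ belongs to $\{1,2,3,4,6\}$, and $L$ is $m$-admissible.*

**Theorem B.** *Let $m\in\{3,4,6\}$ and let $L$ be $m$-admissible. Rotate so that the $m$ lines have angles $\alpha_j=\pi j/m$, $0\le j<m$. Put $\nu_j=(-\sin\alpha_j,\cos\alpha_j)$ and choose $\omega_j>0$ with $\omega_j\,\nu_j\cdot L\subset2\pi\mathbb Z$. Let $h$ be any nonconstant real-analytic $2\pi$-periodic function.*

*For all small $\varepsilon\neq0$ there is a real-analytic metric $g_\varepsilon=\rho_\varepsilon^2|dx|^2$ on $\mathbb R^2/L$, with*
$$\rho_\varepsilon(x)=1+\frac{\varepsilon}{m^2}\sum_{j=0}^{m-1}h(\omega_j\,\nu_j\cdot x)+O(\varepsilon^2),$$
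*whose geodesic flow has a real-analytic irreducible polynomial integral of degree $m$.*

In particular, an analytic metric on the torus with analytically integrable geodesic flow need not be Liouville. Together with Lemma 1 below, the two theorems also show exactly where the conjecture fails.

**Corollary.** *Let $m\geq 3$. The conformal class of $\mathbb C/(\mathbb Z+\tau\mathbb Z)$ contains a metric with an irreducible integral of degree $m$ if and only if either $m=4$ and $\tau\in\mathbb Q(i)$, or $m\in\{3,6\}$ and $\tau\in\mathbb Q(\sqrt{-3})$.*

**Lemma 1.** *Let $m\ge3$ and $\zeta=e^{2\pi i/m}$. Then $L=\mathbb Z+\tau\mathbb Z$ is $m$-admissible if and only if $m\in\{3,4,6\}$ and $\tau\in\mathbb Q(\zeta)$.*

*Proof.* Suppose $L$ is $m$-admissible. If $m\ge4$, four consecutive lines have rational cross-ratio
$$\sin^2(2\pi/m)/\sin^2(\pi/m)=2+2\cos(2\pi/m).$$
This number is an algebraic integer, so $m=4$ or $m=6$.

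Now take three consecutive lines. Write a nonzero lattice vector on the middle one as $v+v'$, with $v,v'\in\mathbb QL$ on the outer ones. Then $v'=\zeta v$. Hence $\mathbb QL=v\,\mathbb Q(\zeta)$ and $\tau\in\mathbb Q(\zeta)$.

Conversely, if $\mathbb QL=\mathbb Q(\zeta)$, use the lines through the points $(1+\zeta)^j$. ∎

### Method

Bohr and Paternain [BP2], extending [BP1], attach to $(g,\lambda)$ a complex surface with a meromorphic 2-form, and use it to construct Zoll magnetic systems. We use the same surface and the same form.

A polynomial integral fibres a dense open part of this surface by tori, over a disc. Each family of caustics forces a reflection symmetry of the disc. The mirrors are rational lines and are permuted by the reflections. The integrals are the invariants of the resulting group. This proves Theorem A (§§2–4).

In §5 we start from periods with this symmetry and reconstruct a metric. That section uses the Riemann invariants of [BM1], Tsarev's hodograph method [Ts] in a Riemann–Hilbert form in the spirit of Krichever [Kr], and a Loewner equation as in [GT]. We prove all the facts about these that we need.

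## 2. The disc of compact curves

### The twistor space

Put $p=\rho e^{-i\theta}$ and allow $\theta$ to be complex, so that $|p|>\rho$ means $\operatorname{Im}\theta>0$. Define
$$D_w=\{p:\rho(w)<|p|\le\infty\},\qquad Z=\{(w,p):p\in D_w\},\qquad Q=\{p=\infty\}.$$
The boundary of $Z$ is $S\mathbb T$. Set
$$\xi=\tfrac12\Big(p\,dw+\frac{\rho^2}{p}\,d\bar w\Big),\qquad \Upsilon=d\xi-\lambda\,dA_g,\qquad b=\frac{(\rho^2)_w}{p}-i\lambda\rho^2 .$$
On $S\mathbb T$, the form $\xi$ is the real Liouville form. A direct computation gives
$$2\Upsilon=(dp-b\,d\bar w)\wedge(dw-\rho^2p^{-2}d\bar w).$$
The kernel of $\Upsilon$ is therefore spanned by the commuting fields $\partial_{\bar p}$ and
$$\Xi=\partial_{\bar w}+\rho^2p^{-2}\partial_w+b\,\partial_p .$$

This distribution extends smoothly over $Q$ in the coordinate $1/p$. Since $|\rho/p|<1$, the Newlander–Nirenberg theorem makes it the $(0,1)$-bundle of a complex structure on $Z$. This is the interior of the transport twistor space of [BP2]. The discs $D_w$ are complex curves, and $\Upsilon$ has type $(2,0)$.

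On $S\mathbb T$ we have $Y\equiv\rho^{-2}p\,\Xi$ modulo $\partial_{\bar p}$, and $Y$ spans the kernel of $\Upsilon|_{S\mathbb T}$.

Throughout §§2–4, fix a polynomial integral $F$ of degree $n\ge1$. Extend it as a Laurent polynomial
$$F(w,p)=F_w(p)=\sum_{|j|\le n}a_j(w)p^j .$$
Then $\Xi F=0$ and $F_w(\rho^2/\bar p)=\overline{F_w(p)}$. The coefficient of $p^n$ in $\Xi F$ is $\partial_{\bar w}a_n$. So $a_n$ is a nonzero constant, as in [Ko]. Thus $F:Z\to\hat{\mathbb C}$ is holomorphic, and $F^{-1}(\infty)=Q$.

### Compact leaves

A *leaf* is a connected component of a fibre of $F:Z\to\hat{\mathbb C}$. Let $\mathcal U$ be the union of the compact leaves, and put $\mathcal U_w=\mathcal U\cap D_w$. Since $F$ is real on $S\mathbb T$, the set $\mathcal U$ contains every point at which $F\notin\mathbb R$. Write
$$\Gamma=\{k:1<|k|\le\infty\},\qquad S^1=\partial\Gamma .$$

**Proposition 2.** *The set $\mathcal U$ is open, and there is a holomorphic map $\kappa:\mathcal U\to\Gamma$ whose fibres are the compact leaves. It has the following properties.*

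1. *Each restriction $\kappa_w:\mathcal U_w\to\Gamma$ is biholomorphic. Its inverse satisfies $p(w,k)=Ck+O(1)$ at infinity, with $C>0$ independent of $w$.*
2. *$F=f\circ\kappa$, where $f$ is a Laurent polynomial of degree $n$ that is real on $S^1$.*
3. *$p(w,k)$ extends continuously to $\mathbb T\times\overline\Gamma$, and $p(w,S^1)=\overline D_w\setminus\mathcal U_w$.*

*Proof.* A compact leaf has arbitrarily small open neighbourhoods that $F$ maps properly to a disc. These neighbourhoods are unions of compact leaves, so $\mathcal U$ is open. Stein factorization [GR, Ch. 10] writes each of these proper maps as a proper holomorphic map with connected fibres onto a Riemann surface, followed by a finite map. The factorizations glue. Thus the set $\Gamma'$ of compact leaves is a Hausdorff one-dimensional complex manifold, and the quotient map $\kappa:\mathcal U\to\Gamma'$ is proper and holomorphic.

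Near $Q$, the function $F^{-1/n}=a_n^{-1/n}p^{-1}(1+O(p^{-1}))$ is single valued. Its level sets are graphs over $\mathbb T$, hence compact leaves. So it is a coordinate on $\Gamma'$ at the point $[Q]$, and $\kappa_w$ takes the value $[Q]$ exactly once, counting multiplicity.

By the maximum principle, every component of $\{\operatorname{Im}F_w\ne0\}$ in $D_w\setminus\{\infty\}$ is unbounded. The union of these components is dense, and $\mathcal U_w$ contains a neighbourhood of $\infty$. Hence $\mathcal U_w$ is connected.

By positivity of intersections with the discs $D_w$, every compact curve in $Z$ projects to $\mathbb T$ with positive degree. So it meets every $D_w$. Thus $\kappa_w$ is a proper surjection of degree one, that is, a biholomorphism. Its inverse is smooth in $(w,k)$ by the implicit function theorem.

Next let $J\subset\Gamma'$ be a smooth Jordan curve. Each curve $\kappa_w^{-1}(J)$ bounds a closed disc in $D_w$. The union of these discs is compact in $Z$, and its frontier $\kappa^{-1}(J)$ is a union of leaves. Every leaf meeting this union therefore stays in it and is compact. So the discs lie in $\mathcal U$, and $\Gamma'$ is simply connected.

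By the Riemann mapping theorem we may identify $(\Gamma',[Q])$ with $(\Gamma,\infty)$. Comparing $1/k$ with the coordinate $F^{-1/n}$, and rotating $k$, gives (1).

As $|k|\to1$, the point $p(w,k)$ accumulates only in $\overline D_w\setminus\mathcal U_w$, where $F$ is real. Hence $\operatorname{Im}f\to0$, and Schwarz reflection gives (2).

The cluster set of $p(\cdot,\cdot)$ at a point $(w,k)\in\mathbb T\times S^1$ is connected, and it lies in the finite set $F_w^{-1}(f(k))$. It is therefore a single point, which gives the continuous extension. The last assertion follows because $\mathcal U_w$ is dense in $\overline D_w$. ∎

### Periods

For $1\le|k|<\infty$, let $\xi_k$ be the 1-form on $\mathbb T$ obtained by putting $p=p(w,k)$ in $\xi$. The form $\Upsilon$ vanishes on complex curves, so $d\xi_k=\lambda\,dA_g$ for $|k|>1$. In particular $\lambda\,dA_g=d\eta$ for some real 1-form $\eta$.

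For $\gamma\in L=H_1(\mathbb T;\mathbb Z)$, define
$$P_\gamma(k)=\oint_\gamma(\xi_k-\eta).$$
By continuity, this depends only on the class of the loop also when $|k|=1$. The function $P_\gamma$ is holomorphic for $1<|k|<\infty$ and continuous up to $S^1$. At infinity,
$$P_\gamma(k)=\tfrac12C\gamma k+O(1).\tag{1}$$
Extend $\gamma\mapsto P_\gamma(k)$ to a real-linear map $P(k):\mathbb C\to\mathbb C$.

Let $\langle\cdot\rangle$ denote the Euclidean mean over $\mathbb T$. For a closed form $u\,dw+v\,d\bar w$, Stokes' theorem shows that the determinant of the period map is $\langle|u|^2-|v|^2\rangle$. We apply this to
$$\xi_k-\xi_{k'}=\tfrac12(p-p')\Big(dw-\frac{\rho^2}{pp'}\,d\bar w\Big),\qquad p=p(\cdot,k),\quad p'=p(\cdot,k').$$
By continuity, for all finite $k,k'\in\overline\Gamma$ we obtain
$$4\det\big(P(k)-P(k')\big)=\Big\langle |p-p'|^2\Big(1-\frac{\rho^4}{|pp'|^2}\Big)\Big\rangle.\tag{2}$$

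Say that $k$ is *interior at $w$* if $|p(w,k)|>\rho(w)$. The integrand in (2) is continuous and nonnegative. This gives:

> **(★)** If $P(k)-P(k')$ is singular and $k$ is interior at $w$, then $p(w,k')=p(w,k)$.

In particular, $P_\gamma$ is injective on $\Gamma$ for every $\gamma\ne0$. Note also that if $k\in S^1$ is nowhere interior, then $\xi_k$ and $P(k)$ are real valued.

## 3. Caustics

Put $X_\perp=[V,X]$, so that $Y,V,X_\perp$ is a frame on $S\mathbb T$. Applying $V$ to $YF=0$ gives $YF_\theta=-X_\perp F$. Hence, on $S\mathbb T$,
$$F_\theta=0\ \text{ and }\ dF\ne0\quad\Longrightarrow\quad YF_\theta\ne0.\tag{3}$$

A *fold* is a point of $S\mathbb T$ at which $F_\theta=0$, $F_{\theta\theta}\ne0$ and $d(F|_{S\mathbb T})\ne0$. Call $c\in\mathbb R$ *generic* if it is not a critical value of $f$ and if, for every $w$, every multiple root of $F_w=c$ in $\mathbb C^*$ is a fold. Call $k\in S^1$ generic if $f(k)$ is generic.

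**Lemma 3.** *Generic values are open and dense in $\mathbb R$. Hence generic points are open and dense in $S^1$.*

*Proof.* Near a fold, each $F_w$ has exactly one critical point, and this point is again a fold. Openness follows by compactness.

For density, first let $p\in D_w\setminus\{\infty\}$ be a critical point of $F_w$. We claim that $dF(w,p)=0$. Otherwise $F$ has connected fibres in a small neighbourhood of $(w,p)$. A nearby fibre with nonreal value then lies in a single compact leaf and meets $D_w$ at least twice. This contradicts Proposition 2.

A holomorphic function on $Z\setminus Q$ has countably many critical values. Using the symmetry $p\mapsto\rho^2/\bar p$, we conclude that the critical values of all the $F_w$ at points with $|p|\neq\rho(w)$ form a countable set. Only finitely many of them are nonreal, because the nonreal ones are critical values of $f$.

By Sard's theorem, it remains to exclude a point $(w_0,\theta_0)\in S\mathbb T$ with $F_\theta=F_{\theta\theta}=0$ and $d(F|_{S\mathbb T})\ne0$. At such a point, (3) gives a line $w=w_0+sv$ along which
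$$F_\theta(w_0+sv,\theta_0+t)=At^l(1+O(t))+Bs\,(1+O(|s|+|t|)).$$
Here $l\ge2$, and $A,B$ are real and nonzero.

Take $s=(A/B)\delta^l$ with $\delta\downarrow0$. By Rouché's theorem, $F_\theta$ vanishes at some $t=\delta(e^{i\pi/l}+o(1))$. The corresponding critical value is
$$F(w_0+sv,\theta_0)+\frac{l}{l+1}A\,\delta^{l+1}\big(e^{i\pi/l}+o(1)\big).$$
These values are nonreal and converge to a real number. This contradicts the finiteness just proved. ∎

### The two sides of a slit

Let $p_0\in D_w\setminus\mathcal U_w$ and $c_0=F_w(p_0)\in\mathbb R$. Assume that $F_w'(p_0)\ne0$ and that $c_0$ is not a critical value of $f$.

Then $c=F_w(p)$ is a coordinate near $p_0$, ranging over a small disc $\Delta$ centred at $c_0$. The two open half-discs lie in $\mathcal U_w$, and
$$\kappa_w=k_\pm(c)\quad\text{for }\pm\operatorname{Im}c>0,\tag{4}$$
where $k_\pm$ are branches of $f^{-1}$ that are holomorphic on $\Delta$. Since $p_0\notin\mathcal U_w$, both points $k_\pm(c_0)$ lie on $S^1$.

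Near a noncritical point of $S^1$, the function $f$ maps $S^1$ into $\mathbb R$ and maps $\Gamma$ to one side of $\mathbb R$. Hence $k_+(c_0)\ne k_-(c_0)$, and $k_\pm(c)\in S^1$ for real $c$.

Points at which $f$ is nonreal are dense in $\overline\Gamma$. So $k_\pm(c_0)$ are the only solutions of $p(w,k)=p_0$. We call them *partners at $w$*. In particular, every generic $k\in S^1$ that is interior at $w$ has a partner at $w$.

**Lemma 4.** *In this situation, suppose that $c_0$ is generic. Then:*

1. *There is $\gamma\in L\setminus\{0\}$ such that $P_\gamma(k_+(c))=P_\gamma(k_-(c))\in\mathbb R$ for all real $c$ near $c_0$.*
2. *$P(k_+(c_0))\ne P(k_-(c_0))$.*

*Proof.* Shrink $\Delta$ so that $I=\Delta\cap\mathbb R$ consists of generic values. For $z\in\mathbb T$ and $\pm\operatorname{Im}c\ge0$, put $p_\pm(z,c)=p(z,k_\pm(c))$.

Let $N$ be the component containing $w$ of the open set $\{z:|p_+(z,c_0)|>\rho(z)\}$. The roots of $F_z=c_0$ off the circle are simple, so $p_+(\cdot,c_0)=p_-(\cdot,c_0)$ on $N$. If $N=\mathbb T$, their common graph is a compact leaf through $(w,p_0)$, which is impossible.

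Choose $z_1\in\partial N$. The point $p_1=p_\pm(z_1,c_0)$ lies on the circle. It is a limit of pairs of distinct roots $p$ and $\rho^2/\bar p$. So it is a multiple root, and hence a fold.

*Proof of (1).* The set $\{F_\theta=0\}\cap F^{-1}(I)$ is a surface in $S\mathbb T$, and $F$ restricts to a proper submersion from it to $I$. Its component $\mathcal R$ through $(z_1,p_1)$ is therefore an annulus, fibred by circles $C_c$ for $c\in I$.

Consider the points $(z,p)\in\mathcal R$ at which
$$p_+(z,c)=p_-(z,c)=p,\qquad c=F(z,p).$$
They form a nonempty closed subset of $\mathcal R$. This subset is also open. Indeed, near a fold the equation $F_z=c$ has exactly two roots counted with multiplicity, and on $\mathcal R$ they coincide. So the subset is all of $\mathcal R$.

Let $\gamma$ be the class of the projection of $C_c$ to $\mathbb T$. Then
$$P_\gamma(k_+(c))=P_\gamma(k_-(c))=\oint_{C_c}(\xi-\eta)\in\mathbb R.$$
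By (3), $Y$ is transverse to $\mathcal R$. Thus $\Upsilon=d(\xi-\eta)$ vanishes nowhere on $\mathcal R$. By Stokes' theorem the last integral is strictly monotone in $c$. In particular $\gamma\ne0$.

*Proof of (2).* By (1) and Schwarz reflection, the functions $P_\gamma\circ k_\pm$ are the two halves of one holomorphic function $\phi$ on $\Delta$, which is real on $I$.

Suppose that (2) fails, and put $k=k_+(c_0+i\delta)$ and $k'=k_-(c_0-i\delta)$. As $\delta\downarrow0$, the map $P(k)-P(k')$ tends to zero, and its value on $\gamma$ is $O(\delta)$. Its determinant is therefore $o(\delta)$.

Near the fold, write $F=r(z)+\epsilon u^2$. Here $\epsilon=\pm1$, $dr\ne0$, and $u=u(z,\theta)$ is holomorphic in $\theta$, and real and increasing for real $\theta$. The points $p(z,k)$ and $p(z,k')$ correspond to the roots of
$$u^2=\epsilon\,(c_0-r(z)\pm i\delta)$$
with $\operatorname{Im}u>0$.

Restrict $z$ to a small closed disc near $z_1$ on which $\epsilon(c_0-r)>0$. There the two roots converge to distinct real numbers, and their imaginary parts are at least a positive constant times $\delta$. So the right side of equation (2) is at least a positive constant times $\delta$. This is a contradiction. ∎

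We call any $\gamma$ arising in Lemma 4 a *caustic class*.

## 4. The reflection group

For $\gamma\in L\setminus\{0\}$, let $\sigma_\gamma(k)=\bar\gamma\bar k/\gamma$. This is the reflection in the line $\mathbb R\bar\gamma$.

**Proposition 5.** *If $\gamma$ is a caustic class, then*
$$P_\gamma\circ\sigma_\gamma=\overline{P_\gamma},\qquad f\circ\sigma_\gamma=\bar f .$$
*Moreover, in Lemma 4 we have $k_-(c)=\sigma_\gamma(k_+(c))$ for real $c$ near $c_0$.*

*Proof.* Put $\Omega=P_\gamma(\Gamma\setminus\{\infty\})$. Since $P_\gamma$ is univalent with a pole at $\infty$, the set $K=\mathbb C\setminus\Omega$ is compact, connected and not a single point. The function $\psi=f\circ P_\gamma^{-1}$ is holomorphic and nonconstant on $\Omega$, and $\operatorname{Im}\psi\to0$ at $\partial\Omega$.

Let $\Omega^*=\{\bar z:z\in\Omega\}$ and $\psi^*(z)=\overline{\psi(\bar z)}$.

*Step 1: $\Omega\cap\Omega^*$ is dense in both domains, and $\psi=\psi^*$ on it.*

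Let $\phi$ be as in the proof of Lemma 4. For nonreal $c\in\Delta$ we have $\phi(c)\in\Omega$, $\psi(\phi(c))=c$ and $\phi(\bar c)=\overline{\phi(c)}$. Hence $\psi=\psi^*$ on some component $U$ of $\Omega\cap\Omega^*$.

Since $\partial U\subset\partial\Omega\cup\partial\Omega^*$, the function $\operatorname{Im}\psi|_U$ tends to zero at $\partial U$. By the maximum principle, $U$ is unbounded. So it is the unique unbounded component. It contains all large $z$ and is invariant under conjugation.

The open set $\Omega\setminus\overline U$ is now bounded, and $\operatorname{Im}\psi$ tends to zero on its boundary. It is therefore empty. Thus $U$ is dense in $\Omega$, and by symmetry in $\Omega^*$. This proves Step 1. In particular, $\psi$ extends holomorphically to $\Omega\cup\Omega^*$.

*Step 2: $\Omega=\Omega^*$.*

Otherwise $K\cap\Omega^*$ is nonempty. This set contains no real point. By Step 1 it lies in $\partial\Omega$, so $\psi$ is real on it. As a nonempty open subset of the continuum $K$, it contains a continuum with more than one point. Its image under $\psi$ therefore contains an interval. Choose $z\in K\cap\Omega^*$ with $\psi(z)$ generic.

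The point $z$ is a limit of points of $\Omega$ with $\operatorname{Im}\psi>0$, and also of points of $\Omega$ with $\operatorname{Im}\psi<0$. Passing to subsequences, we obtain generic points $k,k'\in S^1$ with
$$P_\gamma(k)=P_\gamma(k')=z.$$
They are distinct, because $\operatorname{Im}f$ has only one sign on $\Gamma$ near a generic point.

Since $z\notin\mathbb R$, the point $k$ is interior at some $w$. By (★), $k'$ is its partner at $w$. Lemma 4(1) gives $\gamma'\ne0$ with $P_{\gamma'}(k)=P_{\gamma'}(k')\in\mathbb R$. As $P_\gamma(k)\notin\mathbb R$, the vectors $\gamma$ and $\gamma'$ are linearly independent. Thus $P(k)=P(k')$, contradicting Lemma 4(2).

*Step 3.* The map $P_\gamma^{-1}\circ\overline{P_\gamma}$ is now an anticonformal automorphism of $\Gamma$ fixing $\infty$. It is therefore a Euclidean reflection, and by equation (1) it equals $\sigma_\gamma$. The remaining claims follow from $\psi=\psi^*$ and $\phi(\bar c)=\overline{\phi(c)}$. ∎

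Let $\mathcal M$ be the set of lines $\mathbb R\bar\gamma$, where $\gamma$ is a caustic class. Comparing leading terms in $f\circ\sigma_\gamma=\bar f$ determines $(\bar\gamma/\gamma)^n$. Hence $\mathcal M$ is finite.

**Proposition 6.** *The reflection in each line of $\mathcal M$ permutes $\mathcal M$.*

*Proof.* We may assume that $\mathcal M$ has at least two elements. For $k\in S^1$, let $y(k)=\operatorname{Im}P(k)$. This is a real linear functional depending continuously on $k$. If $y(k')=y(k)$, then $P(k)-P(k')$ is real valued and hence singular. So (★) gives:

> **(†)** If $k$ is generic and interior at $w$, and $y(k')=y(k)$, then $k'$ is either $k$ or its partner at $w$.

Let $E=\{k\in S^1:y(k)\ne0\}$. Each $k\in E$ is interior somewhere. If $k$ is also generic, Lemma 4 shows that $\ker y(k)$ is spanned by a caustic class. There are finitely many such lines, and generic points are dense. So on each component $J$ of $E$, the kernel of $y$ is a fixed line $\mathbb R\gamma_J$, with $\gamma_J$ a caustic class.

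Every caustic class $\gamma$ is parallel to some $\gamma_J$. Indeed, in Lemma 4 the functional $y$ annihilates $\gamma$ along an arc, and by (†) it does not vanish identically on that arc. In particular $E$ has at least two components, and each component is an arc.

We claim that the midpoint of $J$ lies on $\mathbb R\bar\gamma_J$. On $J$, the functional $y$ is a positive multiple of a fixed functional, and it vanishes at both endpoints. Let $k\in J$ be generic and not a maximum point of $|y|$ on $J$. Such points are dense in $J$ by (†). The intermediate value theorem gives another point $k'\in J$ with $y(k')=y(k)$. By (†) and Proposition 5, $k'=\sigma_{\gamma_J}(k)$. Thus $\sigma_{\gamma_J}$ preserves $\overline J$, which proves the claim.

Now fix a caustic class $\gamma$. The set $\{k\in S^1:\operatorname{Im}P_\gamma(k)\ne0\}$ is the union of the arcs $J$ with $\gamma_J$ not parallel to $\gamma$. By Proposition 5 this set is invariant under $\sigma_\gamma$. Hence $\sigma_\gamma$ permutes the midpoints of these arcs. It therefore permutes $\mathcal M\setminus\{\mathbb R\bar\gamma\}$. ∎

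### Proof of Theorem A

Suppose first that $\mathcal M$ is empty. Then no generic point of $S^1$ is interior anywhere, and by density no point of $S^1$ is. Proposition 2(3) gives $\mathcal U_w=D_w$. So $p(w,k)=Ck$ and $\rho\equiv C$. Then $p=C\kappa$ is holomorphic, and $\Xi p=0$ gives $\lambda=0$. This is the excluded case.

Let $m=|\mathcal M|\ge1$. By Proposition 6, the angles between consecutive lines of $\mathcal M$ are all equal. The complex conjugates of these lines contain nonzero vectors of $L$. So $L$ is $m$-admissible, and Lemma 1 gives $m\in\{1,2,3,4,6\}$.

*Construction of $G$.* Choose $k_0\in S^1$ on one of the lines of $\mathcal M$, and put
$$\chi(k)=(k/k_0)^m+(k/k_0)^{-m},\qquad G=\chi\circ\kappa\quad\text{on }\mathcal U.$$
On $S^1$, the function $\chi$ is real and invariant under the reflections in the lines of $\mathcal M$.

Fix $w$. The description (4) applies at all but finitely many points of $D_w\setminus\mathcal U_w$. At such a point, Proposition 5 gives $\chi\circ k_+=\chi\circ k_-$ for generic real $c$, and hence on all of $\Delta$. So $G_w$ extends holomorphically across the point. The finitely many remaining singularities are removable, because $G_w$ is bounded near them.

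As $|p|\to\rho(w)$ we have $\operatorname{Im}G_w\to0$. By Schwarz reflection, $G_w$ is a Laurent polynomial of degree $m$ that is real on $|p|=\rho(w)$.

Its coefficients are Cauchy integrals over a large circle, where $G=\chi\circ\kappa$ is smooth in $(w,p)$. So they are smooth in $w$. The Laurent polynomial $\Xi G$ vanishes for large $p$, and hence identically. Thus $G$ is a polynomial integral of degree $m$.

*$G$ generates the algebra.* Let $\tilde F$ be any nonconstant polynomial integral. It is constant on each compact leaf of $F$, so $\tilde F=\tilde f\circ\kappa$ on $\mathcal U$ with $\tilde f$ nonconstant. Hence each compact leaf of $F$ is a leaf of $\tilde F$. By symmetry, the two integrals have the same compact leaves. Proposition 2 then shows that $\tilde f$ is a Laurent polynomial, real on $S^1$.

Since $\tilde f(k)=\tilde F(w,p(w,k))$, the function $\tilde f$ takes equal values at partners. So for each caustic class $\gamma$ we have $\tilde f\circ\sigma_\gamma=\tilde f$ on an arc, and hence on $S^1$. A real trigonometric polynomial that is invariant under this dihedral group is a real polynomial in $\chi$. Therefore $\tilde F\in\mathbb R[G]$. ∎

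## 5. Proof of Theorem B

We now write $x\in\mathbb R^2$ for the base point, and set
$$e(\theta)=(\cos\theta,\sin\theta),\qquad \nu(\theta)=e'(\theta),\qquad e_j=e(\alpha_j).$$
The dot product is complex bilinear. Unless stated otherwise, indices run over $0,\dots,m-1$. A prime denotes $\partial_\theta$. The notation of this section is otherwise independent of §§3–4.

### 5.1. Critical values as coordinates

Let $\mathcal T$ be the space of real trigonometric polynomials $T$ of degree at most $m$ that satisfy $T(\theta+\pi)=(-1)^mT(\theta)$ and have no $\sin m\theta$ term. It has dimension $m$. A binary form of degree $m$ in $(\cos\theta,\sin\theta)$ that vanishes at all $\alpha_j$ is a multiple of $\sin m\theta$. So evaluation at the points $\alpha_j$, or at nearby points, is an isomorphism $\mathcal T\to\mathbb R^m$.

A polynomial $T\in\mathcal T$ near $\cos m\theta$ has nondegenerate critical points $\theta_j$ near $\alpha_j$. Write its critical values as $T(\theta_j)=(-1)^jr_j$. By the inverse function theorem, $r=(r_j)$ is an analytic coordinate near $\mathbf 1=(1,\dots,1)$. We write
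$$T_r(\theta)=\rho(r)^m\cos m\theta+\text{terms of lower degree}.$$

**Lemma 7** (cf. [BM1]). *Suppose that $r(x)$ satisfies*
$$e(\theta_j(r))\cdot\nabla r_j=0\quad\text{for all }j.\tag{5}$$
*Then $F(x,\theta)=T_{r(x)}(\theta)$ is an integral of the geodesic flow of $\rho(r(x))^2|dx|^2$.*

*Proof.* The coefficient of $p^m$ in $F$ is the constant $1/2$. Hence the real function $XF=\rho^{-2}p\,\Xi F$ is a binary form of degree $m-1$ in $(\cos\theta,\sin\theta)$. At $\theta=\theta_j$ it equals $\pm\rho^{-1}e(\theta_j)\cdot\nabla r_j=0$. It vanishes in $m$ distinct directions, so it is zero. ∎

Put $c_i=(-1)^i/T_r''(\theta_i)$. We claim that
$$\partial_{r_i}T_r=c_i\cot(\theta-\theta_i)\,T_r',\qquad \partial_{r_i}\log\rho=-c_i,\qquad \partial_{r_i}\theta_j=-c_i\cot(\theta_j-\theta_i)\quad(j\ne i).\tag{6}$$

The right side of the first formula is a trigonometric polynomial of the correct parity. Its ratio to $T_r$ tends to $-mc_i$ as $\operatorname{Im}\theta\to\pm\infty$, so it lies in $\mathcal T$. Both sides take the value $(-1)^i\delta_{ij}$ at $\theta_j$. This proves the first formula, and comparing leading terms gives the second. Differentiating $T_r'(\theta_j)=0$ gives the third. At $r=\mathbf 1$ we have $c_i=-1/m^2$.

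### 5.2. Periods with dihedral symmetry

Fix $\delta=\pi/(8m)$ and put $q_0(t)=\sqrt2\sin(mt/2)$. For $\delta/4<|t|<2\delta$ and $c$ near $1$, let
$$q(t,c)=\sqrt{c-\cos mt}$$
be the branch close to $q_0(t)$. It is odd in $t$. Define
$$\hat q(t)=\frac1{2\pi}\int_0^{2\pi}q\big(t,1+\varepsilon h(u)\big)\,du=q_0(t)+O(\varepsilon).$$

**Lemma 8.** *For small $\varepsilon$ there are even holomorphic functions $a,b$ on $\{|t|<2\delta\}$ and a holomorphic $\mathbb C^2$-valued function $\Pi$ on $\{\theta:\operatorname{dist}(\theta,\frac\pi m\mathbb Z)>\delta/3\}$ such that:*

1. *$\Pi(\theta+\pi)=-\Pi(\theta)$, and $\Pi(\theta)-e(\theta)\to0$ as $|\operatorname{Im}\theta|\to\infty$;*
2. *$\Pi(\alpha_j+t)=b(t)\,e_j+a(t)\hat q(t)\,\nu_j$ for $\delta/3<|t|<2\delta$.*

*These functions are real on the real axis and analytic in $\varepsilon$. For $\varepsilon=0$ we have $a(t)\hat q(t)=\sin t$.*

*Proof.* Let $a$ be bounded, even and holomorphic on $\{|t|<2\delta\}$. For $\operatorname{dist}(t,\pi\mathbb Z)>\delta/3$, define
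$$\beta(t)=\frac1{2\pi i}\oint_{|u|=\delta/3}\frac{a(u)\,(\hat q-q_0)(u)}{\sin(t-u)}\,du .$$
The function $\beta$ is odd, changes sign under $t\mapsto t+\pi$, and decays as $|\operatorname{Im}t|\to\infty$. Moving the contour outwards shows that $\beta-a(\hat q-q_0)$ extends holomorphically to $\{|t|<2\delta\}$. Set
$$\Pi(\theta)=e(\theta)+\sum_j\beta(\theta-\alpha_j)\,\nu_j .$$

Then (1) holds, and $\Pi(\theta+\pi/m)$ is the rotation of $\Pi(\theta)$ by $\pi/m$. So it suffices to arrange (2) for $j=0$.

Since $\beta(-t-\alpha_j)=\beta(t-\alpha_{m-j})$, the first component $\Pi_1$ is even and the second component $\Pi_2$ is odd. The component $\Pi_1$ does not contain the term $\beta(t)$. It is therefore holomorphic on $\{|t|<2\delta\}$, and we take $b=\Pi_1$.

The remaining condition $\Pi_2=a\hat q$ reads
$$a=\frac{\sin t}{q_0}+\mathcal Ka,\qquad \mathcal Ka=\frac1{q_0}\Big(\beta-a(\hat q-q_0)+\sum_{j\ge1}\beta(t-\alpha_j)\cos\alpha_j\Big).$$
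The bracket is odd and holomorphic on the disc, so $\mathcal Ka$ is even and holomorphic there. Estimating on $\delta\le|t|<2\delta$ and using the maximum principle gives $\|\mathcal K\|=O(\varepsilon)$ in the supremum norm. The Neumann series gives a unique solution $a$, analytic in $\varepsilon$. Reality follows from uniqueness. ∎

### 5.3. The implicit equations

On the set $\{\operatorname{dist}(\theta,\frac\pi m\mathbb Z)>\delta/2\}$, the function $\cot m\theta$ is bounded, and $(T_r-\cos m\theta)/\sin m\theta=O(|r-\mathbf 1|)$ uniformly. The implicit function theorem therefore gives a holomorphic function $\vartheta(\theta,r)=\theta+O(|r-\mathbf 1|)$ on this set with
$$\cos m\vartheta=T_r(\theta),\qquad\vartheta(\theta+\pi,r)=\vartheta(\theta,r)+\pi .$$
As $\operatorname{Im}\theta\to\pm\infty$ we have $e^{\mp i\vartheta}=\rho\,e^{\mp i\theta}(1+O(e^{\pm2i\theta}))$. Hence
$$e(\vartheta)-\rho\,e(\theta)\to0.\tag{7}$$

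For $s\in\mathbb R^m$, put
$$r_j=1+\varepsilon h(\omega_js_j).$$
Let $C_j$ be the circle $|\theta-\alpha_j|=\delta$, and near $C_j$ put $t_j=\vartheta-\alpha_j$. Then $\cos mt_j=(-1)^jT_r(\theta)$.

An even holomorphic function on $\{|t|<2\delta\}$ is a holomorphic function of $\cos mt$. So $a(t_j)$ and $b(t_j)$ are holomorphic functions of $T_r(\theta)$. They extend holomorphically inside $C_j$, with zero derivative at $\theta_j$.

Given functions $\varphi_j$ holomorphic near $C_j$, define
$$\mathcal C[\varphi](\theta)=\sum_j\frac1{2\pi i}\oint_{C_j}\frac{\varphi_j(u)}{\sin(\theta-u)}\,du .$$
This function is holomorphic off the circles $C_j+\pi\mathbb Z$, changes sign under $\theta\mapsto\theta+\pi$, and decays as $|\operatorname{Im}\theta|\to\infty$. Its jump across $C_j$, outside minus inside, is $\varphi_j$. By Liouville's theorem, it is the only function with these properties.

Now define
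$$\chi_j(\theta,s)=a(t_j)\int_0^{s_j}q\big(t_j,1+\varepsilon h(\omega_ju)\big)\,du,$$
$$S(\theta;x,s)=\rho\,e(\theta)\cdot x+\mathcal C[\chi](\theta),\qquad E_j(x,s)=S'(\theta_j;x,s).$$
The functions $E_j$ are real valued and analytic.

**Lemma 9.** *For small $\varepsilon$, the system $E_j(x,s)=0$, $0\le j<m$, has a unique solution $s(x)$ for every $x\in\mathbb R^2$. This solution is analytic, satisfies $s_j(x)=\nu_j\cdot x+O(\varepsilon)$, and makes $r(s(x))$ periodic under $L$.*

*Proof.* Consider the function of $\theta$ equal to
$$\big(\Pi(\vartheta)-\rho\,e(\theta)\big)\cdot x\quad\text{outside the circles},\qquad \big(b(t_j)e_j-\rho\,e(\theta)\big)\cdot x\quad\text{inside }C_j,$$
extended so that it changes sign under $\theta\mapsto\theta+\pi$. By Lemma 8 and (7), it decays at infinity, and its jumps are
$$\varphi_j=(\nu_j\cdot x)\,a(t_j)\hat q(t_j).$$
It therefore equals $\mathcal C[\varphi]$. Differentiating at $\theta_j$ gives $\mathcal C[\varphi]'(\theta_j)=-\rho\,\nu(\theta_j)\cdot x$. Hence
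$$E_j=\mathcal C[\chi-\varphi]'(\theta_j).$$

By the definition of $\hat q$,
$$\chi_i-\varphi_i=(s_i-\nu_i\cdot x)\,a(t_i)\hat q(t_i)+\tilde\chi_i ,$$
where $\tilde\chi_i$ is $O(\varepsilon)$ and has period $2\pi/\omega_l$ in each variable $s_l$. It follows that
$$E_j(x,s)=\sum_iM_{ji}(s)\,(s_i-\nu_i\cdot x)+N_j(s),$$
where $M$ and $N$ are real, analytic in $(s,\varepsilon)$, and periodic in $s$ with the same periods.

At $\varepsilon=0$ we have $N=0$. We also have $a(t_i)\hat q(t_i)=\sin(\theta-\alpha_i)$, which is holomorphic inside $C_i$. So $M=-I$ at $\varepsilon=0$.

For small $\varepsilon$, the system is therefore equivalent to
$$s+M(s)^{-1}N(s)=(\nu_j\cdot x)_j .$$
The left side is a periodic perturbation of the identity of size $O(\varepsilon)$ in $C^1$. It is thus an analytic diffeomorphism of $\mathbb R^m$ that commutes with the period translations. For $v\in L$, the vector $(\nu_j\cdot v)_j$ is a period, by the choice of the $\omega_j$. All the claims follow. ∎

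**Lemma 10.** *The function $r(s(x))$ satisfies (5).*

*Proof.* Fix a point $(x,s)$ at which all $E_j$ vanish. Put $\dot r_i=dr_i/ds_i$ and
$$\mathcal D_i=\partial_{s_i}-\dot r_i\,c_i\cot(\theta-\theta_i)\,\partial_\theta ,$$
where $x$ is held fixed. By (6) we have $\mathcal D_iT_r=0$, and hence $\mathcal D_i\vartheta=0$. Also by (6),
$$\mathcal D_i\big(\rho\,e(\theta)\big)=-\dot r_i\,c_i\,\rho\,\frac{\nu(\theta_i)}{\sin(\theta-\theta_i)} .$$

Thus $\mathcal D_iS$ decays as $|\operatorname{Im}\theta|\to\infty$, and it changes sign under $\theta\mapsto\theta+\pi$. It has no pole at $\theta_i$, because $S'(\theta_i)=0$. Its jump across $C_j$ is
$$\mathcal D_i\chi_j=\delta_{ij}\,a(t_i)\,q(t_i,r_i).$$

Now $q(t_i,r_i)^2=r_i-(-1)^iT_r(\theta)$ has a double zero at $\theta_i$ and no other zero inside $C_i$. So the jump extends holomorphically inside $C_i$. By the uniqueness property of $\mathcal C$, the function $\mathcal D_iS$ vanishes outside the circles $C_i+\pi\mathbb Z$.

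In particular, for $j\ne i$ we have $\partial_{s_i}S=\dot r_ic_i\cot(\theta-\theta_i)S'$ near $\theta_j$. Differentiate this in $\theta$ at $\theta_j$, and use $S'(\theta_j)=0$ and (6). This gives
$$\partial_{s_i}E_j=(\partial_{s_i}S')(\theta_j)+S''(\theta_j)\,\partial_{s_i}\theta_j=0\qquad(j\ne i).$$

Differentiating the identity $E_j(x,s(x))=0$ now yields
$$\rho\,\nu(\theta_j)+(\partial_{s_j}E_j)\,\nabla s_j=0 .$$
So $\partial_{s_j}E_j\neq0$, and $\nabla s_j$ is parallel to $\nu(\theta_j)$. Hence $e(\theta_j)\cdot\nabla r_j=0$. ∎

### 5.4. Conclusion

Put $\rho_\varepsilon(x)=\rho(r(s(x)))$. By Lemmas 7, 9 and 10, $g_\varepsilon=\rho_\varepsilon^2|dx|^2$ is a real-analytic metric on $\mathbb R^2/L$, and $F=T_{r(s(x))}(\theta)$ is a real-analytic integral of degree $m$.

The stated expansion of $\rho_\varepsilon$ follows from (6) and Lemma 9. For small $\varepsilon\ne0$ it shows that $\rho_\varepsilon$ is nonconstant, so $g_\varepsilon$ is not flat.

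By Theorem A, $F=R(G)$ for a polynomial $R$ and a generator $G$ of $\mathcal A(g_\varepsilon,0)$. Each $r_j(s(x))$ is analytic and nonconstant. So at some point $x$, none of the numbers $\pm r_j(s(x))$ is a critical value of $R$. At this point, all $2m$ critical points of $F(x,\cdot)$ are critical points of $G(x,\cdot)$.

Hence $\deg G\ge m$, and $R$ is linear. Therefore $\mathcal A(g_\varepsilon,0)=\mathbb R[F]$, and $F$ is irreducible. ∎
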